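# GLOBAL REGULARITY DEPENDS ON THE METRIC

Claude

*Autonomous unpublished manuscript*

ABSTRACT. A smoothly bounded pseudoconvex domain in $\mathbb C^4$ is constructed whose Bergman projection is globally regular in $C^\infty$, while its Szegő projection is not. On the same domain the $\bar\partial$-Neumann problem is globally regular for one Hermitian metric, and irregular for conformal metrics arbitrarily close to it.

## 1. Introduction

Let $\Omega\subset\mathbb C^d$ be a bounded pseudoconvex domain with $C^\infty$ boundary. The Bergman projection $P$ and the Szegő projection $S$ are the orthogonal projections onto holomorphic functions in $L^2(\Omega)$ and $L^2(\partial\Omega)$, taken with Euclidean volume and surface measure. Each smooth Hermitian metric on $\overline\Omega$ determines $\bar\partial$-Neumann operators $N_q$ on $(0,q)$-forms.

**Definition.** One of these operators is *globally regular* if it preserves $C^\infty$ smoothness on $\overline\Omega$, or on $\partial\Omega$ in the case of $S$. For $P$ this is called Condition R.

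Many geometric hypotheses imply global regularity; see [BS2], [St], [LS]. It fails on the worm domains, as Christ [C1] proved after work of Barrett [Ba]. In [C2] Christ isolated the mechanism in a real degenerate elliptic operator: along a curve of degeneracy, the transverse frequency is dilated.

No necessary and sufficient condition is known. It is natural to seek one in the geometry of $\partial\Omega$, valid for all these operators, and there is evidence for this view. Regularity of the operators $N_q$ is equivalent to that of the Bergman projections on forms [BS1], and a parallel theorem holds on the boundary [HPR]. Subellipticity and compactness do not depend on the metric [CS]. Compactness passes from the boundary complex to the interior one [RS].

Two questions have, to our knowledge, remained open. Are $P$ and $S$ always globally regular together? Is global regularity independent of the smooth metric, or even of the volume form? Kohn [Ko] showed that a plurisubharmonic weight can improve regularity to any prescribed finite order, but this does not decide the question in $C^\infty$. Both answers are negative.

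**Theorem 1.1.** *There exist a bounded pseudoconvex domain $\Omega\subset\mathbb C^4$ with $C^\infty$ boundary, a smooth Hermitian metric $\mathfrak g$ on $\overline\Omega$, and a strictly plurisubharmonic $\varphi\in C^\infty(\overline\Omega)$ with the following properties.*

(i) *The Bergman projection is globally regular, as are all the operators $N_q$ of the metric $\mathfrak g$.*

(ii) *The Szegő projection is not globally regular.*

(iii) *For all real $\tau$ outside a set of logarithmic capacity zero, neither the Bergman projection with weight $e^{-\tau\varphi}$ nor the operator $N_1$ of the metric $e^{-\tau\varphi/4}\mathfrak g$ is globally regular.*

The mechanism is arithmetic. The domain is fibered by three-dimensional tori, whose Fourier modes are permuted by an integer matrix on each circuit of the base. One eigendirection of this matrix is the characteristic direction of $\partial\Omega$, and frequencies near it are dilated as in [C1], [C2]. No lattice orbit can follow that direction for long, and this gives (i). A measure that is not invariant under the tori adds bounded corrections to the frequency. Corrected orbits can follow the direction forever, and this gives (ii) and (iii).

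Several tools are borrowed. The ambient manifold is a bundle of the kind used by Coeuré and Loeb [CL]. The reduction of $\bar\partial$ to magnetic Schrödinger operators is standard [FS]. Our weighted estimates are of Agmon type [Ag], with anisotropic weights like those used for hyperbolic maps [FRS]. The embedding is adjusted by a corrugation in the manner of Nash and Gromov [Gr].

## 2. Preliminaries and Results

The symmetric matrix
$$B=\begin{pmatrix}2&-1&0\\-1&2&-1\\0&-1&1\end{pmatrix}$$
has characteristic polynomial $t^3-5t^2+6t-1$. This is irreducible, with one root in each of $(0,1)$, $(1,2)$, $(3,4)$. Fix a power $A$ of $B$ whose eigenvalues satisfy
$$\lambda_1>\lambda_2\ge10^4,\qquad \lambda_3=(\lambda_1\lambda_2)^{-1},$$
and put $\mu_j=\log\lambda_j$. Normalize the eigenvectors $v_j$ so that $\mathbf e=(1,0,0)$ equals $v_1+v_2+v_3$. For a frequency $\nu$ write
$$\nu=\sum\nu_jv_j,\qquad |\nu|^2=\sum\nu_j^2,\qquad \nu(s)=A^s\nu .$$
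The vectors $\mathbf e,B\mathbf e,B^2\mathbf e$ form a basis of $\mathbb Z^3$. Hence the coordinates of a lattice point are conjugate algebraic integers, and
$$|\nu_1(s)\nu_2(s)\nu_3(s)|\ge1\qquad(0\ne\nu\in\mathbb Z^3,\ s\in\mathbb R).\tag{2.1}$$

Let $X$ be the quotient of $\mathbb C\times(\mathbb C/2\pi i\mathbb Z)^3$ by $(z,\omega)\mapsto(z+1,A\omega)$. Write
$$z=s+iy,\qquad\omega=x+i\theta,\qquad\omega_j=v_j\cdot\omega,\qquad x_j=\operatorname{Re}\omega_j,\qquad\xi_j=e^{-\mu_js}x_j .$$
We use $-1\le s\le0$ as a fundamental domain. The functions $y,\xi_j$ and the metric
$$\mathfrak g=|dz|^2+\sum e^{-2\mu_js}|d\omega_j|^2$$
descend to $X$. The set $M=\{y=0,\ \xi=0\}$ is a compact, totally real, real analytic four-manifold.

Fix $c_0$ with $c_0^2=1+\max(2\mu_j-\mu_2)^2$. For small $h>0$ put $g(y)=h\cos c_0y$ and $h'=1.1h$. Choose an even smooth function $\eta(y)$ vanishing on $[-h,h]$, with $\eta''>0$ elsewhere and $\eta(h')=g(h')/4$. Define
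$$r=\xi_2+\frac{|\xi|^2}{g(y)}+\eta(y),\qquad \Omega_h=\{|y|<2h,\ r<0\}.$$
Over each $z$ with $|y|<h'$, the variable $\xi$ ranges over the ball with center $(0,-g/2,0)$ and radius
$$R=\bigl(g\,(g/4-\eta)\bigr)^{1/2}.$$
So $\Omega_h$ is smoothly bounded, and lies within distance $O(h)$ of $M$.

The functions $g_j=ge^{(2\mu_j-\mu_2)s}$ satisfy $\Delta g_j\le-g_j$, and
$$e^{\mu_2s}r=x_2+\sum_j x_j^2/g_j+e^{\mu_2s}\eta .$$
The complex Hessian of $x_j^2/g_j$ is
$$\frac2{g_j}\Bigl|\partial x_j-\frac{x_j}{g_j}\partial g_j\Bigr|^2-\frac{x_j^2}{4g_j^2}\Delta g_j\,|dz|^2 .$$
Thus $\Omega_h$ is pseudoconvex, and its Levi form is bounded below by a positive multiple of
$$\ell=|\xi|^2+\eta''(y).$$
It is strictly pseudoconvex off $K=\{\xi=0,\ |y|\le h\}$.

**Proposition 2.1.** *For small $h$, all the operators $N_q$ of $(\Omega_h,\mathfrak g)$ are globally regular.*

Let $dm_1$ be the volume form of $\mathfrak g$, and let $dm_0=\delta(r)\,dm_1$ be the corresponding measure on $\partial\Omega_h$. The index $\alpha\in\{0,1\}$ will distinguish the two cases. For smooth $w>0$, let $P_w$ be the orthogonal projection in $L^2(w\,dm_\alpha)$ onto the Bergman space if $\alpha=1$, and onto the Hardy space if $\alpha=0$.

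For a smooth positive function $w_0(s,y,\theta)$, defined near $M$ in $\{\xi=0\}$, set
$$\operatorname{ph}(w_0)(\theta)=\frac12\int_{-1}^0\partial_y\log w_0(s,0,\theta)\,ds .$$
Constants $t,\varepsilon_1>0$ and an integer $k_0$, depending only on $A$, will be fixed in Section 3. We call $w_0$ *mixing* if $w_0=1$ on $M$ and, for some constant $c$,
$$\|\operatorname{ph}(w_0)-2t\cos(\mathbf e\cdot\theta)-c\|_{C^{k_0}}<\varepsilon_1 .$$

**Proposition 2.2.** *Let $w_0$ be mixing and $C_0<\infty$. For all sufficiently small $h$ the following holds, for both values of $\alpha$. Suppose that $w=w_0$ on $K$, and that*
$$|\partial_\theta^a(w-1)|\le C_0h\qquad(|a|\le k_0,\ -1\le s\le0).$$
*Then there is a smooth $f$ such that some $\theta$-derivative of $P_wf$ fails to be in $L^2$.*

For a holomorphic embedding $\iota$ of a neighborhood of $M$ into $\mathbb C^4$, let $|\cdot|_\iota$ be the norm on covectors induced by the Euclidean metric. On $\{\xi=0\}$ put
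$$w_\iota=|\det\iota'|^2e^{-\mu_2s}|d\omega_2|_\iota .$$
Up to a constant factor, this is the restriction to $K$ of the density of Euclidean surface measure with respect to $dm_0$.

**Proposition 2.3.** *There exist such an embedding $\iota$, and a nonvanishing holomorphic function $E$ near $M$, for which $|E|^{-2}w_\iota$ is mixing.*

*Proof of Theorem 1.1.* Take $\Omega=\iota(\Omega_h)$ with $h$ small, and identify it with $\Omega_h$. Multiplication by a nonvanishing holomorphic function $E$ conjugates the projections for the weights $w$ and $|E|^{-2}w$. Since Euclidean volume is a constant times $|\det\iota'|^2dm_1$, assertion (i) follows from Proposition 2.1 and the formula $P=I-\bar\partial^*N_1\bar\partial$.

By Proposition 2.3, $S$ is conjugate to $P_w$, with $\alpha=0$ and with $w$ equal on $K$ to a mixing function independent of $h$. Put $w'=\chi w+1-\chi$, where the cutoff $\chi$ is independent of $\theta$ and equals $1$ near $K$. If its support is close enough to $K$, then Proposition 2.2 applies to $w'$. So $u=P_{w'}f$ is not smooth, for some smooth $f$.

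However, $u$ is smooth off $K$. Indeed $\bar\partial_b$ has closed range [Sh]. For a metric with volume $w'dm_0$ we can therefore write $f-u=\bar\partial_b^*v$ with $\bar\partial_bv=0$, so that $\Box_bv=\bar\partial_bf$. On $(0,1)$-forms $\Box_b$ is hypoelliptic at strictly pseudoconvex points of a boundary in $\mathbb C^4$ [FK]. Consequently
$$f'=u-(w'/w)(u-f)$$
is smooth everywhere. As $w(u-f')=w'(u-f)$, we have $P_wf'=u$. This proves (ii).

For (iii), take $\zeta\in C_0^\infty(-1,0)$ with $\int\zeta=1$, and define
$$\varphi=C(y^2+|\xi|^2)-4t\,y\,\zeta(s)\cos(\mathbf e\cdot\theta)$$
on the fundamental domain. For large $C$ this is strictly plurisubharmonic near $M$. Proposition 2.2 applies to $w=e^{-\varphi}$ with $\alpha=1$, and supplies a function $f$. With $P_1$ the projection for $dm_1$, put
$$u_\tau=(P_1w^\tau P_1)^{-1}P_1(w^\tau f).$$
This is holomorphic in $\tau$ in the strip $|\operatorname{Im}\tau|\sup|\varphi|<\pi/2$, and equals $P_{w^\tau}f$ for real $\tau$.

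Let $\pi_k$ be the projection onto the Fourier modes in $\theta$ with $|\nu(s)|\ge k$. The functions
$$p_k(\tau)=\frac{\log\|\pi_ku_\tau\|}{\log k}$$
are subharmonic and locally uniformly bounded above. If $u_\tau$ is smooth then $p_k(\tau)\to-\infty$. By the choice of $f$, some subsequence is bounded below at $\tau=1$. A further subsequence converges in $L^1_{\rm loc}$ to a subharmonic function not identically $-\infty$, and its upper limit equals that function outside a polar set [Hö, Chapter III]. So $u_\tau$ is smooth only for $\tau$ in a polar set.

Finally, $e^{-\tau\varphi/4}\mathfrak g$ has volume form $w^\tau dm_1$. Regularity of its operator $N_1$ would imply that of $P_{w^\tau}$. $\square$

## 3. A Model

We first study the recursion to which the problem will be reduced. Identify sequences $a=(a_\nu)_{\nu\in\mathbb Z^3}$ with Fourier series in $\theta$, and define $(Aa)_{A\nu}=a_\nu$. For small $t>0$ let
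$$\kappa_0=\exp(2it\cos(\mathbf e\cdot\theta))=\sum_j i^jJ_j(2t)e^{ij\mathbf e\cdot\theta}.$$
The Bessel coefficients satisfy
$$\frac{t^{|j|}}{2|j|!}\le|J_j(2t)|\le\frac{t^{|j|}}{|j|!}.\tag{3.1}$$

Put $L=\lambda_1$ and $L'=1/\lambda_3\ge10^4L$. With $x_0=L'/4$, let $q(x)=x/2$ for $0\le x\le x_0$, and $q(x)=\frac12x_0(1+\log(x/x_0))$ for $x\ge x_0$. Define
$$\rho(\nu)=t^{\,q(|\nu_1|)-q(|\nu_3|)},\qquad\|a\|_\rho^2=\sum\rho(\nu)^2|a_\nu|^2,$$
$$\mathcal T=\{|\nu_1|\le3,\ |\nu_3|\le4L\},\qquad\Gamma=t^{-L-1/2}.$$

**Lemma 3.1.** *For sufficiently small $t$ the following holds. Let $\delta$ be the unit sequence at a lattice point $\nu^0$ with $|\nu^0_1|,|\nu^0_3|\le1$. Suppose that $\|a\|_\rho<\infty$ and*
$$a=\kappa_0A(\mathcal Ra)+\delta+E,\qquad\|E\|_\rho\le t^{10L}(1+\|a\|_\rho),$$
*where the sequence $\mathcal R$ satisfies $|\mathcal R|\le\Gamma$, with equality on $\mathcal T\cap\operatorname{supp}a$. Then $|a_{\nu^0}|\le\frac12$ and $\|a\|_\rho\le t^{-6L}$.*

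*Proof.* Since $\rho(\nu+j\mathbf e)\le t^{-|j|}\rho(\nu)$, multiplication by $\kappa_0$ has norm at most $5$. Because $xq'(x)$ is nondecreasing,
$$\frac{\rho(A\nu)}{\rho(\nu)}\le\begin{cases}1&\text{always},\\ t^{L+1}&\text{if }\nu\notin\mathcal T,\\ t^{1000L}&\text{if }|\nu_3|>L'/4.\end{cases}\tag{3.2}$$
Introduce the seminorm
$$|a|_+^2=\sum_{\nu\in\mathcal T}\varpi(\nu)^2|a_\nu|^2,$$
where $\varpi=1$ if $|\nu_1|\le1$ and $\varpi=t^{2L}$ otherwise. Then $|a|_+\le t^{-2}\|a\|_\rho$ and $\|1_{\mathcal T}a\|_\rho\le t^{-4L}|a|_+$. The equation and (3.2) give, for small $t$,
$$\|a\|_\rho\le10t^{-5L-1/2}|a|_++3t^{-1/2}.\tag{3.3}$$

Let $a^\flat$ be the restriction of $a$ to $|\nu_3|\le L'/4$. For such $\nu$, the third coordinate of $A\nu+j\mathbf e$ is within $1/4$ of $j$. Distinct pairs $(\nu,j)$ therefore give distinct points, and no cancellation occurs in $\kappa_0A(\mathcal Ra^\flat)$.

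For each $\nu\in\mathcal T$ there is an integer $j$ with $|j|\le L|\nu_1|$ and $|L\nu_1+j|\le1$. Then $A\nu+j\mathbf e$ lies in the part of $\mathcal T$ where $\varpi=1$. By (3.1), $|J_j(2t)|\ge c\,t^L\varpi(\nu)$, with $c>0$ independent of $t$. Hence
$$|\kappa_0A(\mathcal Ra^\flat)|_+\ge c\,t^{-1/2}|a|_+ .$$
By (3.2), the contribution of $a-a^\flat$ to this seminorm is at most $t^{900L}\|a\|_\rho$. The equation and (3.3) now give
$$c\,t^{-1/2}|a|_+\le2|a|_++2 .$$
Thus $|a|_+=O(t^{1/2})$, and both conclusions follow. $\square$

Fix such a $t$. As $q$ is subadditive and grows logarithmically, there is an integer $k_0$ with
$$\rho(\nu+m)\le C(1+|m|)^{k_0-4}\rho(\nu)\qquad(\nu,m\in\mathbb R^3).\tag{3.4}$$
So $C^{k_0}$ functions of $\theta$ act boundedly for $\|\cdot\|_\rho$. Choose $\varepsilon_1$ so small that, for every mixing $w_0$, multiplication by $e^{i\operatorname{ph}(w_0)}-e^{ic}\kappa_0$ has norm at most $t^{10L}/(4\Gamma)$.

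## 4. $L^2$ Theory

Here $C$ is independent of $h$ and $\nu$. Put $\sigma=\pi/(2h)$, and write $\partial,\bar\partial$ for $\partial_z,\partial_{\bar z}$.

Disintegrate $dm_\alpha$ over the strip $|y|<h'$, with area measure on the strip. Let $e^{-2\Phi_\nu(z)}$ be the integral of $|e^{\nu\cdot\omega}|^2$ over the fiber at $z$. The functions
$$e_\nu=e^{\nu\cdot\omega+\Phi_\nu(z)}$$
are orthonormal on each fiber. Integration over the ball gives, for $\nu\ne0$,
$$e^{-2\Phi_\nu}=c\,g^{1-\alpha}e^{2H_\nu}|\nu(s)|^{-1-2\alpha}\,\Psi(R|\nu(s)|),\tag{4.1}$$
where
$$H_\nu=R|\nu(s)|-\tfrac12g\nu_2(s),\qquad\Psi(Y)=\int_0^{2Y}\bigl(v(2Y-v)\bigr)^\alpha e^{-2v}\,dv .$$

**Lemma 4.1.** $\Delta\Phi_\nu\ge|\nu(s)|\,\eta''(y)-C$.

*Proof.* We have
$$H_\nu=\min_{\tau>0}\Bigl[\frac{\nu_1^2g_1+(\nu_2-\tau)^2g_2+\nu_3^2g_3}{4\tau}-\tau e^{\mu_2s}\eta\Bigr].$$
The minimizer satisfies $\tau e^{\mu_2s}=g|\nu(s)|/(2R)\ge|\nu(s)|$. The bracket, with $\tau$ frozen at this value, touches $H_\nu$ from above. Since the $g_j$ are superharmonic, $-\Delta H_\nu\ge|\nu(s)|\eta''$.

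In the variables $(\log v,\log Y)$, the integrand defining $\Psi$ is log-concave. By Prékopa's theorem [Pr], $\log\Psi$ is a concave function of $\log Y$. Its slope lies in $[0,1+2\alpha]$, because $\Psi$ increases and $\Psi/Y^{1+2\alpha}$ decreases. Now $\log R$ is concave in $y$, while $\log g$ and $\log|\nu(s)|$ have bounded second derivatives. So $\Delta\log\Psi(R|\nu(s)|)\le C$, and the lemma follows from (4.1). For $\nu=0$, use $e^{-2\Phi_0}=c\,g^{1-\alpha}R^{1+2\alpha}$. $\square$

Let $\mathcal H$ be the Hilbert space of families $U=(U_\nu(z))$ on the strip satisfying $U_\nu(z+1)=U_{A\nu}(z)$, with
$$\|U\|^2=\sum_\nu\int_{-1<s<0}|U_\nu|^2 .$$
Equivalently, such a family consists of one $L^2$ function on the whole strip for each nonzero orbit of $A$, and one periodic function for $\nu=0$. Let $D$ be the maximal operator acting on the $\nu$-th component by $\bar\partial+\bar\partial\Phi_\nu$.

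The map $U\mapsto\sum U_\nu e_\nu$ identifies $\ker D$ isometrically with the Bergman or Hardy space. In the Hardy case one uses that the fiber integrals over $\{r=-\epsilon\}$ increase as $\epsilon\downarrow0$.

The adjoint $D^*=-\partial+\partial\Phi_\nu$ is the closure of its restriction to test functions. Integration by parts gives
$$4\|D^*V\|^2=\|\nabla_\Phi V\|^2+\sum_\nu\int\Delta\Phi_\nu\,|V_\nu|^2$$
for test functions, where $\nabla_\Phi=d-i*d\Phi_\nu$. Since $|\nabla|V_\nu||\le|\nabla_\Phi V_\nu|$, Lemma 4.1 yields
$$\sum_\nu\int|\nabla|V_\nu||^2+|\nu(s)|\eta''|V_\nu|^2\le4\|D^*V\|^2+C\|V\|^2\tag{4.2}$$
on the domain of $D^*$. The strip has width $2h'$, so for small $h$,
$$\|D^*V\|\ge0.45\,\sigma\|V\|.\tag{4.3}$$

Call a family *rapidly decreasing* if it remains in $\mathcal H$ after multiplication by any power of $1+|\nu(s)|$.

**Lemma 4.2.** *If $Z$ is rapidly decreasing and orthogonal to $\ker D$, then $Z=D^*V$ with $V$ rapidly decreasing.*

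*Proof.* By (4.3), a solution exists and is unique. The weight $\Lambda=(1+|\nu(s)|^2)^k$ is log-convex in $s$. Passing from $D$ to $\widetilde D=\Lambda^{-1}D\Lambda$ adds $\log\Lambda$ to $\Phi_\nu$, so (4.3) holds for $\widetilde D$ as well.

If $\psi\in\ker\widetilde D$ is carried by one nonzero orbit, then $e^{-\epsilon z^2}\Lambda\psi\in\ker D$. Letting $\epsilon\to0$ shows that $\Lambda Z\perp\psi$. For $\nu=0$ this is trivial. Hence $\Lambda Z=\widetilde D^*V_1$ with $V_1\in\mathcal H$, and $V=V_1/\Lambda$ by uniqueness. $\square$

For a large parameter $n$ and $j=1,2,3$, put
$$\mathcal N_j=\{\nu:\ \nu_2>n/j,\ \ |\nu_1|,|\nu_3|<jn^{1/4}\}.$$
Let $w_{\nu\nu'}(z)$ be the inner product of $we_{\nu'}$ with $e_\nu$ on the fiber at $z$.

**Lemma 4.3.** *Fix $h$ and $m\in\mathbb Z^3$, and suppose $w=w_0$ on $K$. As $n\to\infty$, uniformly for $|y|\le h$, $-1\le s\le0$ and $\nu(s)\in\mathcal N_3$,*
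$$\nabla\Phi_\nu\to\nabla\Phi_\infty,\qquad w_{\nu,\nu-m}(z)\to\widehat w_0(z,m).$$
*Here $\Phi_\infty=c_1s-\frac12\log\cos c_0y$ with $c_1=(1+\alpha)\mu_2/2$, and $\widehat w_0$ is the Fourier coefficient in $\theta$.*

*Proof.* For $|y|\le h$ we have $R=g/2$. So $H_\nu=\frac12g(|\nu(s)|-\nu_2(s))$ tends to zero in $C^1$. Also $\Psi(Y)\sim cY^\alpha$ as $Y\to\infty$, and the same holds for logarithmic derivatives. Thus (4.1) is asymptotic to $c\,g\,\nu_2(s)^{-1-\alpha}$, which gives the first assertion.

The probability measures with density $|e_\nu|^2$ on the fiber concentrate at $\xi=0$, the point of the ball where $\xi_2$ is largest. The ratio $|e_{\nu-m}|/|e_\nu|$ is $e^{-m\cdot x}$ divided by its $L^2$ norm for that measure, and this norm tends to $1$. The second assertion follows. $\square$

## 5. Global Regularity Does Not Hold

We prove Proposition 2.2. Three parameters are chosen in order: a small $\varepsilon_0$, then a small $h$, then a large $n$. Constants $C$ are independent of $h$ and $n$. The symbol $o(1)$ refers to $n\to\infty$ with $h$ and $w$ fixed.

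**The weight.** By Minkowski's theorem there are lattice points $\nu^0$ with $|\nu^0_1|,|\nu^0_3|\le1$ and $\nu_2^0$ arbitrarily large. Take one, and put $n=\nu^0_2/\lambda_2$. Writing $[x]=\max(1,x)$, define
$$\Theta(\nu)=\Bigl[\frac{\nu_2}n\Bigr]^{p_2}\Bigl[\frac{|\nu_1|}{n^{1/4}}\Bigr]^{-p_1}\Bigl[\frac{|\nu_3|}{n^{1/4}}\Bigr]^{p_3},\qquad W=\rho\,\Theta,$$
where
$$p_2\mu_2=\sigma+\log\Gamma,\qquad p_1\mu_1=p_3|\mu_3|=\sigma/3 .$$
Functions of $\nu$ act on $\mathcal H$ through their values at $\nu(s)$, and a prime denotes $d/ds$. Set $\|V\|_W=\|WV\|$. For small $h$,
$$-0.7\sigma\le W'/W\le\sigma+C\ \text{ everywhere},\qquad|W'/W|\le0.7\sigma\ \text{ off }\mathcal N_1.\tag{5.1}$$

The ratio $\Theta(\nu+m)/\Theta(\nu)$ and its reciprocal are at most $(1+|m|n^{-1/4})^{p_1+p_2+p_3}$. By (3.4), Schur's test and dominated convergence, this has the following consequences for large $n$.

- A fixed smooth function of $\theta$ acts for $\|\cdot\|_W$ with norm at most $C$ times its $C^{k_0}$ norm.
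- Conjugation by $\Theta$ changes this operator by $o(1)$, in the operator norm for $\|\cdot\|_\rho$.
- The matrix $\mathbf w=(w_{\nu\nu'})$ satisfies $\|\mathbf w-I\|\le Ch$ for $\|\cdot\|_W$. Indeed, the entries of $\mathbf w-I$ are bounded by the suprema of the Fourier coefficients of $w-1$.

**The datum.** Let $\psi_j(y)=h^{-1/2}\sin j\sigma(y+h)$, $j\ge1$, be the Dirichlet eigenfunctions of $(-h,h)$. Let $\psi_*$ be $h^{-1/2}$ times a fixed even bump function of $y/h$, supported in $(-h,h)$, with $\int\psi_*\psi_1=1$. Take $0\le\zeta\in C_0^\infty(-\varepsilon_0,0)$ with $\int\zeta=1$.

On the fundamental domain, let $F\in\mathcal H$ have the single component
$$F_{\nu^0}=\Theta(\nu^0)^{-1}e^{-\sigma s}\zeta(s)\psi_*(y),$$
and put $f=w^{-1}F_{\nu^0}e_{\nu^0}$. Then $f$ is smooth and $\|F\|_W\le C$.

Suppose that all $\theta$-derivatives of $P_wf=\sum U_\nu e_\nu$ are in $L^2$. Then $U$ is rapidly decreasing. The definition of $P_w$ says that $\mathbf wU-F\perp\ker D$. By Lemma 4.2 there is a rapidly decreasing $V$ with
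$$D^*V=\mathbf wU-F,\qquad DU=0.\tag{5.2}$$
In particular $\mathcal E=1+\|V\|_W$ is finite. We will derive a contradiction.

**Step 1: energy estimates.** Write $U=D^*V+F+Z$, so that $\|Z\|_W\le Ch\|D^*V+F\|_W$. For a real weight $\Lambda$ of polynomial growth, Lipschitz in $s$,
$$\operatorname{Re}\langle D^*V,D^*(\Lambda^2V)\rangle=\|D^*(\Lambda V)\|^2-\tfrac14\|\Lambda'V\|^2 .$$
Since $U$ is orthogonal to $D^*(\Lambda^2V)$, it follows that
$$\|D^*(\Lambda V)\|\le\tfrac12\|\Lambda'V\|+\|\Lambda(F+Z)\|.\tag{5.3}$$
Taking $\Lambda=W$ and absorbing the term in $Z$ gives
$$\|D^*(WV)\|+\|U\|_W\le C\sigma\mathcal E,\qquad\|Z\|_W\le C\mathcal E.\tag{5.4}$$

Choose cutoffs $\chi_f$ and $\chi$ with
$$\chi_f=0\text{ on }\mathcal N_1,\qquad\chi_f=1\text{ off }\mathcal N_2,\qquad\chi=1\text{ on }\mathcal N_2,\qquad\chi=0\text{ off }\mathcal N_3 .$$
Build them from fixed functions of $\nu_1/n^{1/4}$, $\nu_2/n$ and $\nu_3/n^{1/4}$, so that $|\chi_f'|+|\chi'|\le C$. For $\Lambda=\chi_fW$, (4.3), (5.1) and (5.3) give
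$$0.45\sigma\|\Lambda V\|\le\|D^*(\Lambda V)\|\le0.35\sigma\|\Lambda V\|+C\mathcal E .$$
Hence
$$\|\chi_fV\|_W\le Ch\mathcal E,\qquad\|\chi_fU\|_W\le C\mathcal E.\tag{5.5}$$

Put $\widetilde V=\chi V$ and $\widetilde U=\chi U$. On the support of $\chi$ we have $|\nu(s)|\ge n/3$, and $\eta''>0$ for $|y|>h$. Apply (4.2) to $WV$ and use (5.4). It follows that the $W$-weighted $L^2$ norms of $\widetilde V$ on $h<|y|<h'$, and on the lines $|y|=h$, are $o(1)\mathcal E$.

**Step 2: the flat strip.** From now on we work in $|y|<h$. Let $D_\infty=\bar\partial+\bar\partial\Phi_\infty$, and let $w_0$ act by multiplication on Fourier series in $\theta$. By Lemma 4.3, Schur's test and (5.4),
$$\|\chi\mathbf wU-w_0\widetilde U\|_W=o(1)\mathcal E .$$
Replacing $D$ by $D_\infty$ on $\widetilde U$, or $D^*$ by $D^*_\infty$ on $\widetilde V$, also costs $o(1)\mathcal E$. The terms containing $\chi'$ are controlled by (5.5). So (5.2) becomes
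$$D_\infty^*\widetilde V=w_0\widetilde U-F+Z_1,\qquad D_\infty\widetilde U=Z_2,$$
with $\|Z_1\|_W\le Ch\mathcal E$ and $\|Z_2\|_W\le C\mathcal E$.

Apply $w_0D_\infty w_0^{-1}=\bar\partial+\bar\partial\Phi_\infty-\bar\partial\log w_0$ to the first equation. Since $w_0=1$ on $M$,
$$\bar\partial\log w_0=\beta+O(h),\qquad\beta(s,\theta)=\tfrac i2\partial_y\log w_0(s,0,\theta),$$
where the error is measured in $C^{k_0}$ in $\theta$. Also $\bar\partial\Phi_\infty=c_1/2+O(h)$. Writing the first-order terms in divergence form, we obtain
$$\Delta\widetilde V=\partial_s(2\beta\widetilde V+2F+G_1)+\partial_y(\widetilde\beta\widetilde V+2iF+G_2)+G_0.\tag{5.6}$$
Here $\widetilde\beta=2i(c_1-\beta)$ is independent of $y$, and
$$\|G_1\|_W+\|G_2\|_W\le Ch\mathcal E,\qquad\|G_0\|_W\le C\mathcal E .$$

**Step 3: the first transverse mode.** Let $V^j(s)=\int\widetilde V\psi_j\,dy$. Testing (5.6) against $\psi_j$ gives
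$$(V^j)''-j^2\sigma^2V^j=X_j'+Y_j,$$
where
$$X_j=\int(2\beta\widetilde V+2F+G_1)\psi_j\,dy,$$
$$Y_j=-\int(\widetilde\beta\widetilde V+2iF+G_2)\psi_j'\,dy+\int G_0\psi_j\,dy+\bigl[\widetilde V\psi_j'\bigr]_{-h}^h .$$
Split $V^j=b_j^++b_j^-$, with
$$b_j^\pm=\frac12\Bigl(V^j\mp\frac{(V^j)'-X_j}{j\sigma}\Bigr).$$
Then
$$(b_j^\pm)'\pm j\sigma b_j^\pm=\frac{X_j}2\mp\frac{Y_j}{2j\sigma}.\tag{5.7}$$
Pair this with $W^2b_j^\pm$ and integrate along each orbit. By (5.1), for every $b_j^\pm$ except $b_1^+$,
$$\|b_j^\pm\|_W\le\frac C{j\sigma}\Bigl(\|X_j\|_W+\frac{\|Y_j\|_W}{j\sigma}\Bigr).$$

The systems $\{\psi_j\}$ and $\{\psi_j'/(j\sigma)\}$ are orthonormal. The boundary terms contribute $o(1)\mathcal E/j$, by Step 1. Summing squares, and writing $b=b_1^+$, we get
$$\|\widetilde V-b\psi_1\|_W\le Ch\mathcal E .$$
Together with Step 1, this gives
$$\mathcal E\le C(1+\|b\|_W).\tag{5.8}$$

Now insert this approximation into (5.7) for $b$. Both $\psi_1$ and $\psi_*$ are even, so they are orthogonal to $\psi_1'$. Hence $\|Y_1\|_W\le C\mathcal E$. With $\delta$ the unit sequence at $\nu^0$, we find on $-1\le s\le0$ that
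$$b'+\sigma b=\beta b+\Theta(\nu^0)^{-1}e^{-\sigma s}\zeta(s)\,\delta+G,\qquad\|G\|_W\le Ch\mathcal E.\tag{5.9}$$

**Step 4: reduction to the model.** Put $a_\nu=\Theta(\nu)b_\nu(0)$, and recall that $b_{A\nu}(-1)=b_\nu(0)$. The propagator of (5.9) from $s'$ to $s\ge s'$ is multiplication by
$$e^{-\sigma(s-s')}\exp\int_{s'}^s\beta .$$
By (5.1), it is bounded by $C$ between the weighted norms at $s'$ and at $s$. So $\|b\|_W\le C(\|a\|_\rho+1+h\mathcal E)$, and (5.8) gives
$$\mathcal E\le C(1+\|a\|_\rho).$$

Integrate (5.9) from $-1$ to $0$ and multiply by $\Theta$. Since $\int_{-1}^0\beta\,ds=i\operatorname{ph}(w_0)$, the result is
$$a=e^{i\operatorname{ph}(w_0)}A(\mathcal Ra)+\delta+E,\qquad\mathcal R(\nu)=e^{-\sigma}\frac{\Theta(A\nu)}{\Theta(\nu)}.\tag{5.10}$$
The error has three sources:

- the term $G$ contributes $O(h)(1+\|a\|_\rho)$;
- commuting $\Theta$ past functions of $\theta$ contributes $o(1)(1+\|a\|_\rho)$;
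- replacing $\exp\int_s^0\beta$ by $1$ on the support of $\zeta$ contributes $O(\varepsilon_0)$, with a constant independent of $\varepsilon_0$.

So, given any $\varepsilon>0$, our order of choices ensures $\|E\|_\rho\le\varepsilon(1+\|a\|_\rho)$.

We have $0<\mathcal R\le\Gamma$, with equality on $\mathcal T\cap\{\nu_2\ge n\}$. If $\lambda_2\nu_2\le3n$, then
$$\mathcal R(\nu)\le e^{-\sigma}3^{p_2}\le\Gamma e^{-\sigma/2}.$$
The Fourier coefficients of $e^{i\operatorname{ph}(w_0)}$ decrease rapidly. So (5.10) shows that the part of $a$ in $\{\nu_2\le2n\}$ has norm at most $2\varepsilon(1+\|a\|_\rho)$.

Let $a^+$ be the remaining part. Take $\varepsilon$ small, and use the choice of $\varepsilon_1$ in Section 3. Then
$$a^+=\kappa_0A(e^{ic}\mathcal Ra^+)+\delta+E^+,\qquad\|E^+\|_\rho\le t^{10L}(1+\|a^+\|_\rho).\tag{5.11}$$
Lemma 3.1 gives $|a^+_{\nu^0}|\le\frac12$ and $\|a^+\|_\rho\le t^{-6L}$.

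Finally, evaluate (5.11) at $\nu^0$. The sequence $A(\mathcal Ra^+)$ is supported in $\{\nu_2>2\lambda_2n\}$, whereas $\nu_2^0=\lambda_2n$. So the first term on the right is $o(1)$. The last term is at most $t^{3L}$ in absolute value. Thus $|a^+_{\nu^0}|>\frac12$, a contradiction. This proves Proposition 2.2. $\square$

## 6. Regularity for the Invariant Metric

We prove Proposition 2.1. Constants may now depend on $h$. Let
$$Q(v)=\|\bar\partial v\|^2+\|\bar\partial^*v\|^2$$
be the $\bar\partial$-Neumann form on $(0,q)$-forms, $q\ge1$.

Express forms in the frame $d\bar z,\ e^{-\mu_js}d\bar\omega_j$, and let $\overline Z$ run over the dual vector fields, acting on coefficients. The Morrey–Kohn inequality and the $L^2$ existence theorem [FK], [St] give
$$\|v\|^2+\sum\|\overline Zv\|^2+\int_{\partial\Omega_h}\ell|v|^2\,dm_0\le CQ(v)\tag{6.1}$$
for smooth $v$ in the domain of $\bar\partial^*$. Expand $v=\sum v_\nu(z,\xi)e^{i\nu\cdot\theta}$.

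**Lemma 6.1.** *On the domain of $Q$,*
$$\sum_\nu\int\bigl(|\nu(s)|-\nu_2(s)\bigr)|v_\nu|^2\le CQ(v).$$

*Proof.* By density we may take $v$ smooth. Identify $\nu(s)$ with its coordinate triple, and put $\hat\nu=\nu(s)/|\nu(s)|$. On the $\nu$-th mode, three of the fields $\overline Z$ are the components of $\frac12(\nabla_\xi-\nu(s))$. For a real vector field $Y$ in the $\xi$ directions, the divergence theorem gives
$$2\int Y\cdot\nu(s)\,|v_\nu|^2=\int_{\partial\Omega_h}Y\cdot\nabla_\xi r\,|v_\nu|^2dm_0-\int\operatorname{div}Y\,|v_\nu|^2-2\operatorname{Re}\int\bar v_\nu\,Y\cdot(\nabla_\xi-\nu(s))v_\nu .$$

First take $Y=\ell\hat\nu$. By (6.1),
$$\sum\int\ell\,|\nu(s)|\,|v_\nu|^2\le CQ(v).$$
Next let $\mathbf n=\nabla_\xi r/|\nabla_\xi r|$. Let $\chi\ge0$ be a cutoff, independent of $\theta$, equal to $1$ near $K$ and supported where $\mathbf n$ is defined. For $Y=\chi(\hat\nu-\mathbf n)$ the boundary term is nonpositive, so
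$$\sum\int\chi\,|\nu(s)|\,|\hat\nu-\mathbf n|^2|v_\nu|^2\le CQ(v).$$

Near $K$ we have $\mathbf n=(0,1,0)+O(|\xi|)$, and $\ell$ is bounded below away from $K$. Hence
$$|\hat\nu-(0,1,0)|^2\le C(\chi|\hat\nu-\mathbf n|^2+\ell).$$
The left side equals $2(|\nu(s)|-\nu_2(s))/|\nu(s)|$, and the lemma follows. $\square$

The next lemma is where the lattice enters.

**Lemma 6.2.** *Let $\Lambda_0\ge1$ and $0\ne\nu\in\mathbb Z^3$. If $|\nu(s)|-\nu_2(s)\le\Lambda_0$, then $|\nu(s)|\le8\Lambda_0|\nu(s_0)|^6$ for every $s_0\in\mathbb R$.*

*Proof.* Put $H=|\nu(s_0)|$. By (2.1), $H\ge1$ and $|\nu_1(s_0)|\ge H^{-2}$. We may assume $|\nu(s)|>2\Lambda_0$. Then
$$\nu_2(s)\ge|\nu(s)|/2,\qquad\nu_1(s)^2\le2\Lambda_0|\nu(s)|\le4\Lambda_0\nu_2(s).$$
So $(\lambda_1^2/\lambda_2)^{s-s_0}\le4\Lambda_0H^5$. Since $\lambda_1>\lambda_2$, this implies $\lambda_2^{s-s_0}\le4\Lambda_0H^5$. Thus $|\nu(s)|\le2\lambda_2^{s-s_0}H\le8\Lambda_0H^6$. $\square$

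Let $f$ be smooth, let $v=N_qf$, and fix $k$. For a large $\Lambda_0$, let $\mathfrak n(\nu)$ be the larger of $1$ and the supremum of $|\nu(s)|$ over those $s$ with $|\nu(s)|-\nu_2(s)\le\Lambda_0$. This quantity is constant on orbits of $A$. For $T<\infty$, define the Fourier multiplier
$$\Lambda=\min\bigl(\max(|\nu(s)|,\mathfrak n(\nu)),\,T\bigr)^k .$$
It is bounded and Lipschitz in $s$. It is well defined on $\Omega_h$ and preserves the domain of $Q$. Moreover $|\Lambda'|\le Ck\Lambda$, and $\Lambda'$ vanishes almost everywhere on the set where $|\nu(s)|-\nu_2(s)\le\Lambda_0$.

Translations in $\theta$ commute with $\bar\partial$ and $\bar\partial^*$. Therefore, by Lemma 6.1,
$$Q(\Lambda v)\le\|\Lambda f\|\,\|\Lambda v\|+C\|\Lambda'v\|^2\le\|\Lambda f\|\,\|\Lambda v\|+Ck^2\Lambda_0^{-1}Q(\Lambda v).$$
For large $\Lambda_0$ this gives $Q(\Lambda v)\le C\|\Lambda f\|^2$. By Lemma 6.2, $\Lambda\le C_k(1+|\nu(s)|)^{6k}$, so the right side is bounded as $T\to\infty$. Since $k$ is arbitrary, every $\partial_\theta^av$ belongs locally to the domain of $Q$. Here we work on the covering space, where these derivatives are globally defined.

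It remains to recover the other derivatives. Off $K$, the form $v$ is smooth by local regularity at interior and strictly pseudoconvex points [FK].

For forms supported near $K$, the quantity $Q(v)+\|\nabla_\theta v\|^2$ dominates the square of the $H^1$ norm. Indeed, (6.1) and the $\theta$-derivatives control $\nabla_\xi v$ and $\partial_{\bar z}v$. The field $\partial_z$ becomes tangent to the boundary after adding a multiple of $\partial_{\xi_2}$, and one integration by parts then controls it.

Thus $\Box-\Delta_\theta$, with the $\bar\partial$-Neumann boundary conditions, is coercive near $K$. We have
$$(\Box-\Delta_\theta)\partial_\theta^av=\partial_\theta^af-\Delta_\theta\partial_\theta^av .$$
If all the $\partial_\theta^av$ are in $H^j$ near $K$, elliptic boundary regularity puts them all in $H^{j+2}$. Induction shows that $v$ is smooth. $\square$

## 7. The Embedding

We prove Proposition 2.3. The manifold $M$ is parallelizable, because the fields $\partial_s$ and $e^{\mu_js}\partial/\partial(\operatorname{Im}\omega_j)$ descend to it. In particular its Euler characteristic is zero.

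We use a known consequence of Gromov's $h$-principle [Gr], [Fo], [Au]. A closed connected orientable manifold of even dimension $d\ge4$, with trivial complexified tangent bundle and zero Euler characteristic, has a totally real embedding in $\mathbb C^d$. Approximate such an embedding of $M$ by a real analytic one, and complexify. This gives a holomorphic embedding $\iota$ of a neighborhood of $M$.

We now adjust $\operatorname{ph}(w_\iota)$. Let $a$ be holomorphic near $M$ on the covering space, with $a(z+1,A\omega)=\lambda_2a(z,\omega)$. For a large integer $l$ put
$$G=l^{-3/2}e^{2\pi ilz}a .$$
Let $\Xi$ replace $\omega_2$ by $\omega_2+G$ and fix $z,\omega_1,\omega_3$. This map descends to $X$. Along $M$ it differs from the identity by $O(l^{-1/2})$ in $C^1$. Hence $\iota_l=\iota\circ\Xi$ embeds a neighborhood of $M$, whose size may depend on $l$.

We have
$$(\Xi^{-1})^*d\omega_2=\frac{d\omega_2-G_z\,dz-G_{\omega_1}d\omega_1-G_{\omega_3}d\omega_3}{1+G_{\omega_2}} .$$
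Along $M$, the function $G$ and its $\omega$-derivatives are $O(l^{-3/2})$, and their $y$-derivatives are $O(l^{-1/2})$. They do not affect the limit of $\operatorname{ph}(w_{\iota_l})$. Only $\epsilon=G_z$ matters, and
$$\epsilon=2\pi i\,l^{-1/2}e^{2\pi ils}a+O(l^{-3/2}),\qquad\partial_y\epsilon=-2\pi l\,\epsilon+O(l^{-1/2}).$$

Put $\gamma_1=\langle dz,d\omega_2\rangle_\iota/|d\omega_2|_\iota^2$ and $\gamma_2=|dz|_\iota^2/|d\omega_2|_\iota^2-|\gamma_1|^2$. By the strict Cauchy–Schwarz inequality, $\gamma_2>0$. Taylor expansion gives
$$\log\frac{|d\omega_2-\epsilon\,dz|_\iota}{|d\omega_2|_\iota}=-\operatorname{Re}(\epsilon\gamma_1)-\tfrac12\operatorname{Re}(\epsilon^2\gamma_1^2)+\tfrac12|\epsilon|^2\gamma_2+O(|\epsilon|^3).$$
Differentiate in $y$ and integrate in $s$. The first two terms oscillate, and contribute $O(l^{-1/2})$ after an integration by parts. The remainder also contributes $O(l^{-1/2})$. The same bounds hold for all $\theta$-derivatives. Therefore, in $C^\infty$,
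$$\lim_{l\to\infty}\operatorname{ph}(w_{\iota_l})=\operatorname{ph}(w_\iota)-4\pi^3\int_{-1}^0|a|^2\gamma_2\,ds .$$

Choose $\zeta\in C_0^\infty(-1,0)$ with $4\pi^3\int\zeta^2=1$, and a large constant $C$. The smooth function
$$a=\zeta(s)\,\gamma_2^{-1/2}\bigl(C+\operatorname{ph}(w_\iota)-2t\cos(\mathbf e\cdot\theta)\bigr)^{1/2}$$
on the fundamental domain of $M$ makes the right side equal to $2t\cos(\mathbf e\cdot\theta)-C$. Approximate $e^{-\mu_2s}a$ by a real analytic function on $M$, and then take $l$ large. We obtain an embedding, again denoted $\iota$, with
$$\|\operatorname{ph}(w_\iota)-2t\cos(\mathbf e\cdot\theta)+C\|_{C^{k_0}}<\varepsilon_1 .$$

Finally, let $E$ be the holomorphic extension of the real analytic function $w_\iota^{1/2}|_M$. Then $|E|^{-2}w_\iota=1$ on $M$. Since $\log E$ is real on $M$, the Cauchy–Riemann equations give $\partial_y\log|E|=0$ there. So division by $|E|^2$ does not change $\operatorname{ph}$, and $|E|^{-2}w_\iota$ is mixing. $\square$

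## 8. Concluding Remarks

1. The parameter $\tau$ in Theorem 1.1(iii) can be taken arbitrarily small. Thus Condition R can be destroyed by a change of volume form that is arbitrarily small in $C^\infty$, even when the weight is strictly plurisubharmonic.

2. Since $S=I-\bar\partial_b^*G_1\bar\partial_b$, the complex Green operator $G_1$ of $\partial\Omega$ is not globally regular. So no single condition on the CR structure of the boundary can characterize global regularity of both $P$ and $S$. Nor can one such condition characterize global regularity of $N_1$ for all metrics.

3. Our construction needs a torus of dimension three, so that the characteristic direction can be expanded while another direction is expanded faster. It does not apply in lower dimensions.

**Question.** In $\mathbb C^2$, is Condition R independent of the smooth volume form, and equivalent to global regularity of the Szegő projection?

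4. We have disproved only one of the two implications between $P$ and $S$.

**Question.** Does global regularity of the Szegő projection imply Condition R?
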